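# Polygons and shells with several cores cloak by anomalous localized resonance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\nabla\cdot((A+i\eta)\nabla u)=f$ in the plane as $\eta\to0$, where $A=-1$ in a bounded domain $\Omega$ and $A=1$ elsewhere. A circular shell is known to cloak sources placed within a critical radius. We show that this effect requires neither symmetry, nor a smooth interface, nor a core, and we give a geometric rule for the cloaking region. The rule applies to every triangle, to every rectangle other than the square, and to families of shells with any number of circular cores. A dipole in the region is cloaked, and we find the exact order of its dissipation. For a source outside the region, the dissipation tends to zero and the field converges there. For polygons this is a limiting absorption principle at the critical contrast $-1$. The cloaking region of an equilateral triangle fills it out to a regular hexagon.

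**MSC:** 35Q60, 31A25, 30F30

**Keywords:** cloaking, anomalous localized resonance, corners, quadratic differentials

## 1. Introduction

Cloaking by anomalous localized resonance was first found for a circular shell of negative permittivity [11, 9]. Its mathematical setting is the equation

$$\nabla\cdot(a_\eta\nabla u_\eta)=f\ \text{ on }\mathbb R^2,\qquad \nabla u_\eta\in L^2(\mathbb R^2),\qquad a_\eta=A+i\eta, \tag{1.1}$$

where $0<\eta\le1$ and

$$A=-1\ \text{ in }\Omega,\qquad A=+1\ \text{ outside }\Omega .$$

Here $\Omega$ is a bounded domain whose boundary consists of finitely many disjoint Jordan curves. Each curve is real analytic, except that the outer one may be a convex polygon. The holes of $\Omega$ are the cores; there may be none. The source is $f=\nabla\cdot G$, where $G\in L^2(\mathbb R^2;\mathbb R^2)$ vanishes in $\Omega$. By the Lax–Milgram lemma, $u_\eta$ exists and is unique up to a constant. The dissipated power is

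$$E_\eta=\frac\eta2\int|\nabla u_\eta|^2 .$$

**Definition 1.1 (Resonance and cloaking).** The source is *resonant* if $\limsup_{\eta\to0}E_\eta=\infty$. It is *cloaked*, as seen from an open set $W$, if $E_\eta\to\infty$ and $\nabla u_\eta/\sqrt{E_\eta}\rightharpoonup0$ in $L^2(W)$.

Thus a cloaked source, rescaled to deliver unit power, produces no field in $W$ in the limit. This is the criterion of [2]. Where $u_\eta$ is harmonic, the convergence is locally uniform.

For the shell $1<|x|<R$, a dipole is cloaked if it lies within the radius $R^{3/2}$ and is non-resonant beyond it [9, 2]. Kohn, Lu, Schweizer and Weinstein [8] asked whether such behavior survives outside the radial setting. They proved that resonant sources exist within $R^{3/2}$ for any core inside the unit disc. For a slightly eccentric core they proved non-resonance beyond $R^3$. We address a sharp form of their question.

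**Question:** *Which shapes cloak, and what replaces the circle of radius $R^{3/2}$?*

Separation of variables locates the resonant sources for confocal ellipses [5], a solid ellipse [3] and intersecting discs [7]. Alexopoulos [1] recently obtained sharp thresholds for an explicit family of small deformations of the annulus. Nguyen [10] proved cloaking for doubly complementary media, in which the whole shell is a mirror image of parts of both the matrix and the core.

Corners add a further difficulty. They produce an interval of essential spectrum for the Neumann–Poincaré operator [14], and the contrast $-1$ corresponds to its midpoint. Perfekt's limiting absorption principle [13] holds inside this interval but excludes the midpoint. To our knowledge, cloaking has not been established for any polygon or for any shell with more than one core.

Our answer is a geometric rule. As a Riemann surface, $\Omega$ is made of strips of equal height, one on each side of $\Omega$, glued along a graph. Reflect each strip across its side. The union of the mirror images is the cloaking region $\mathcal C$, and $W$ denotes what lies outside $\overline{\Omega\cup\mathcal C}$. We call $\Omega$ *admissible* if the graph is trivalent and the mirror images do not overlap (Definition 2.2). Our main results are the following.

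(i) For admissible $\Omega$ and any source in $W$, we have $E_\eta\to0$. The field converges in $W$ to the solution of an elliptic problem in which $\partial W$ is sewn to itself (Theorem 4.2).

(ii) A dipole at $z\in\mathcal C$ is cloaked, and
$$E_\eta\asymp\eta^{-\omega(z)}\log(1/\eta).$$
Here $\omega$ is harmonic in $\mathcal C$, equal to $1$ on $\partial\Omega$ and to $0$ on $\partial W$ (Theorem 5.2). A polarizable dipole in $\mathcal C$ becomes invisible without any rescaling (Corollary 5.3).

(iii) For a general source, resonance is governed by the harmonic continuation of its Newtonian potential into $\mathcal C$ (Theorem 5.4). This extends the radial result of [2].

(iv) Every triangle is admissible. So are all rectangles other than the square, an open dense set of convex polygons with angles less than $2\pi/3$, and families of circular shells with any number of cores (Section 6).

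For the radial shell the graph is the circle $|x|=\sqrt R$, and the rule returns $R^{3/2}$. What is new is the treatment of corners and of junctions of the graph.

The proof writes the lossless energy as $Q(Bb,Bb)$. Here $b$ is the trace on $\partial\Omega$, $B$ is an explicit smoothing operator, and $Q$ is a nondegenerate indefinite form. The loss acts as a frequency cut-off, and a truncated indefinite form can be singular. We exclude this by constructing a test operator that makes $Q$ coercive up to compact terms and also preserves the range of $B$. The key is an inequality for logarithmic energies at a triple junction (Lemma 3.1).

Several ideas come from earlier work. Testing with reflected functions is the T-coercivity method [4]. The cancellation of a negative layer by its mirror image goes back to [12] and is central in [10]. The decomposition into strips comes from the theory of quadratic differentials and from open string theory [15, 16, 6].

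Admissibility is a real restriction. In particular, the square is not covered (Remark 3.2). For sources in $\mathcal C$ we prove cloaking in the sense of Definition 1.1. We do not prove the stronger radial property that $u_\eta$ itself remains bounded far away.

**Notation.** We identify $\mathbb R^2$ with $\mathbb C$. Functions are complex valued, and forms are antilinear in the second argument. We write $Q(k)$ for $Q(k,k)$. The space $\dot H^1$ consists of locally $H^1$ functions with square integrable gradient. Constants $c,C>0$ do not depend on $\eta$, and $\asymp$ means that two quantities are comparable up to such constants.

## 2. The geometry and the reduced problem

### 2.1 The spine and the cloaking region

The *sides* $L_1,\dots,L_N$ of $\Omega$ are its analytic boundary curves and the open edges of the polygon, if there is one.

**Definition 2.1 (Spine).** A *spine* is a finite connected graph $\Gamma\subset\Omega$ with analytic edges and the following properties.

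1. Exactly one edge, called a *leg*, tends to each corner. All other ends of edges are *junctions*, where at least three edges meet. We also allow a single closed curve without junctions.
2. The set $\Omega\setminus\Gamma$ has $N$ components $F_j$, the *faces*. There is a conformal map $\zeta_j=x+iy$ of $F_j$ onto $S_j=T_j\times(0,1)$ under which $L_j$ corresponds to $y=0$ and $\Gamma$ to $y=1$. Here $T_j=\mathbb R$ if $L_j$ is a segment, and $T_j=\mathbb R/\lambda_j\mathbb Z$ for some $\lambda_j>0$ if $L_j$ is closed.
3. On each edge $e$, the coordinates of the adjacent faces $F_j,F_l$ are related by $x_l=c_e-x_j$.

The coordinate $x$ makes $\Gamma$ a metric graph whose legs have infinite length. Spines exist and are unique, apart from the case of a simply connected domain without corners [16]. Sections 2–5 do not use this fact.

**Definition 2.2 (Admissible domain).** The domain $\Omega$ is *admissible* if it has a spine such that:

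- **(A1)** exactly three edges meet at each junction;
- **(A2)** the Schwarz reflection $\sigma_j$ in $L_j$ extends to an anticonformal map from a neighborhood of $\overline{F_j}$ into $\mathbb C$. The maps $\sigma_j\circ\zeta_j^{-1}$ are injective on $T_j\times(0,1]$, and their images are disjoint from each other and from $\overline\Omega$.

We assume admissibility until Section 6, and we set

$$F_j^*=\sigma_j(F_j),\qquad \mathcal C=\bigcup_jF_j^*,\qquad W=\mathbb R^2\setminus\overline{\Omega\cup\mathcal C}.$$

We use $(x,y)\in S_j$ as coordinates on both $F_j$ and $F_j^*$. Dirichlet integrals are unchanged by this. On $\mathcal C$ we define $\omega=1-y$.

At a junction $v$, three straight angles are glued together. Hence there is a conformal coordinate $w$ in which the faces are sectors of opening $2\pi/3$, and the distance to $v$ along $\Gamma$ is $|w|^{3/2}$. By (A2) these three faces are distinct, and so are the three points $\sigma_j(v)$.

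At a corner $a$ of angle $\alpha$, the two adjacent faces form a half-strip of width $2$, with a conformal coordinate $\zeta$. By Schwarz reflection, $(z-a)^{\pi/\alpha}$ is a holomorphic function of $e^{-\pi\zeta/2}$ with a simple zero. So the leg is $C^1$ up to $a$ and tangent to the bisector.

It follows that $\partial W$ consists of piecewise $C^1$ Jordan curves without cusps. In particular, $\mathbb R^2\setminus\overline W$ is a bounded Lipschitz domain.

### 2.2 The trace space

Let $D=-i\,d/dx$ on $T_j$. Integrals in the frequency $\xi$ are sums when $T_j$ is a circle. Put

$$[g]^2=\int\xi\tanh\xi\,|\hat g|^2d\xi,\qquad \Lambda(g)=\int\xi\coth\xi\,|\hat g|^2d\xi\asymp[g]^2+\|g\|_{L^2}^2 .$$

The seminorm $[g]$ is finite when $g'\in H^{-1/2}$; the function $g$ need not decay. The number $[g]^2$ is the least energy of a function on $S_j$ with trace $g$ on one boundary line. The number $\Lambda(g)$ is the least energy if the trace on the other line must vanish. For families $k=(k_1,\dots,k_N)$ we sum these quantities over $j$.

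Define the *pairing* $P$ by $(Pk)_j(x)=k_l(c_e-x)$ for $x$ on the edge $e$ between $F_j$ and $F_l$. Let $H=\bigoplus_jH^{1/2}(T_j)$, and let $X$ be the Hilbert space of families with

$$[k]^2+\|k-Pk\|_{L^2}^2<\infty,$$

taken modulo a common constant. We normalize representatives by $\int_0^1k_1\,dx=0$. Poincaré's inequality, passed from face to face across the edges, then bounds $k$ in $H^{1/2}_{\rm loc}$.

On each leg, mollify one of the two components of $k$ and cut it off near the junction. This gives

$$k=g+h,\qquad g=Pg,\qquad \|g'\|_{L^2}+\|h\|_H\le C\|k\|_X, \tag{2.1}$$

where $g$ is supported on the legs, at distance at least $1$ from the junctions. In particular,

$$\|k_j\|_{H^{1/2}(n,n+2)}\le C(1+|n|)^{1/2}\|k\|_X. \tag{2.2}$$

**Lemma 2.3 (Traces).** *Read in the coordinates $x$, the traces on $\partial\Omega$ and on $\partial W$ each define a bounded map from $\dot H^1(\mathbb R^2)$ onto $X$, with a bounded right inverse.*

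*Proof.* The seminorm $[k]$ of a trace is bounded by the energy in the strips. The difference $k-Pk$ is an integral of $\partial_y$-derivatives across two strips (for $\partial\Omega$) or four strips (for $\partial W$), so it lies in $L^2$.

Conversely, given $k$, use (2.1). Take the function $g(x)$ on all faces and mirror faces. For $\partial\Omega$, add on all of them an extension of $h$ that vanishes at $y=1$. For $\partial W$, add on the mirror faces an extension of $h$ that vanishes at $y=0$. Traces match across all edges and sides, and points have zero capacity. So the result lies in $H^1(\mathbb R^2\setminus\overline W)$, and it extends to the plane because this domain is Lipschitz. ∎

For $b\in X$, let $u_b\in\dot H^1(\mathbb R^2)$ be harmonic off $\partial\Omega$ with trace $b$. From now on $X$ carries the equivalent inner product $\langle b,\beta\rangle=\int\nabla u_b\cdot\nabla\bar u_\beta$, with norm $\|\cdot\|$.

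### 2.3 Factorization of the energy

For $k\in X$ we introduce two affine spaces. In both, $v=(v_j)$ is a family of finite energy functions on the strips with $v(\cdot,0)=0$.

- $\mathcal A_-(k)$ consists of all $v$ for which $k+v(\cdot,1)$ is $P$-invariant. We regard $v$ as a function on $\Omega\setminus\Gamma$.
- $\mathcal A_+(k)$ consists of all pairs $(v,U)$ with $U\in\dot H^1(W)$ and $U|_{\partial W}=k+v(\cdot,1)$. We regard the pair as a function on $\mathcal C\cup W$.

Let $Q_\pm(k)$ be the least Dirichlet energy in $\mathcal A_\pm(k)$, and let $V_\pm(k)$ be the minimizer. It depends linearly on $k$, and

$$Q_\pm(k,\kappa)=\int\nabla V_\pm(k)\cdot\nabla\bar V\qquad\text{for every }V\in\mathcal A_\pm(\kappa). \tag{2.3}$$

Both forms are bounded on $X$. For $Q_+$ take $v=0$ and use Lemma 2.3. For $Q_-$ take $v(\cdot,1)=-h$ with $h$ as in (2.1). We set

$$Q=Q_+-Q_-,\qquad B=\operatorname{sech}D .$$

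The operator $B-1$ maps $X$ boundedly into $H$, so $B$ is bounded on $X$. Its range is dense, since $BH$ is dense in $H$ and $k=Bk+(k-Bk)$.

**Lemma 2.4 (Factorization).** *Let $Eb=\cosh((1-y)D)\,Bb$. Then $u_b$ equals $Eb+V_-(Bb)$ in the faces, $Eb+V_+(Bb)$ in the mirror faces, and $V_+(Bb)$ in $W$. Moreover,*

$$\int A\nabla u_b\cdot\nabla\bar u_\beta=Q(Bb,B\beta).$$

*Proof.* The function $Eb$ is harmonic in the strips and has energy $[b]^2$. Its traces are $b$ at $y=0$ and $Bb$ at $y=1$, and its normal derivative vanishes at $y=1$. So it is orthogonal to every $v$ that vanishes at $y=0$.

The functions with trace $b$ on $\partial\Omega$ are exactly those obtained by adding $Eb$, on the strips, to elements of $\mathcal A_-(Bb)$ and $\mathcal A_+(Bb)$. Hence the least interior and exterior energies are $[b]^2+Q_-(Bb)$ and $[b]^2+Q_+(Bb)$. Subtract and polarize. ∎

Let $u_G\in\dot H^1(\mathbb R^2)$ vanish in $\Omega$ and solve $\Delta u_G=f$ outside $\overline\Omega$. Then $u_\eta=u_{b_\eta}+u_G/(1+i\eta)$, where

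$$Q(Bb_\eta,B\beta)+i\eta\langle b_\eta,\beta\rangle=\ell(\beta)\quad\text{for all }\beta\in X, \tag{2.4}$$

with $\ell(\beta)=\int G\cdot\nabla\bar u_\beta$. By orthogonality,

$$E_\eta=\frac\eta2\|b_\eta\|^2+O\big(\eta\|G\|_{L^2}^2\big). \tag{2.5}$$

### 2.4 The welded problem

Call $\varphi\in\dot H^1(W)$ *welded* if its trace on $\partial W$ is $P$-invariant. Such functions live on the surface obtained by identifying the two mirror images of each edge of $\Gamma$. The *welded problem* is to find a welded $u_0$ with

$$\int_W\nabla u_0\cdot\nabla\bar\varphi=\int_WG\cdot\nabla\bar\varphi\qquad\text{for all welded }\varphi. \tag{2.6}$$

The surface is connected, so the solution is unique up to a constant.

**Lemma 2.5.** *Let $G$ vanish outside $W$, and put $\ell_0(\kappa)=\int_WG\cdot\nabla\overline{V_+(\kappa)}$. If $Q(k,\cdot)=\ell_0$ on $X$, then $V_+(k)+u_G$ solves (2.6) in $W$. If $Q(k,\cdot)=0$, then $k=0$ in $X$.*

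*Proof.* Put $V=V_+(k)+u_G$. Let $V'\in\mathcal A_+(\kappa)$ and $V''\in\mathcal A_-(\kappa)$. Both $u_G$ and $V'-V_+(\kappa)$ belong to $\mathcal A_+(0)$. So (2.3) and the equation for $u_G$ give

$$\int\nabla V\cdot\nabla\bar V'-\int\nabla V_-(k)\cdot\nabla\bar V''=\int_WG\cdot\nabla\bar V'.$$

First take any $v'$ vanishing at $y=0$, with $\kappa=-v'(\cdot,1)$, $V'=(v',0)$ and $V''=v'$. This shows that $V$ and $V_-(k)$ coincide as functions on the strips. Hence the trace of $V$ from $W$ equals $k+V_-(k)(\cdot,1)$, which is $P$-invariant. Next take a welded $\varphi$, with $\kappa=\varphi|_{\partial W}$, $V'=(0,\varphi)$ and $V''=0$. This gives (2.6).

If $G=0$, then $V$ is constant on $W$. By Lemma 2.3, its strip part $v$ can be completed to an element of $\mathcal A_+(0)$. This element is orthogonal to $V$, so $v=0$. Thus $k$ is constant. ∎

## 3. Estimates that are uniform in the loss

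### 3.1 The model junction

Divide the $w$-plane into three sectors $\Sigma_j$ of opening $2\pi/3$, and parametrize $\partial\Sigma_j$ by $x=\pm|w|^{3/2}$. Let $\rho_{jl}$ be the reflection that exchanges $\Sigma_j$ and $\Sigma_l$. For compactly supported $k_1,k_2,k_3\in H^{1/2}(\mathbb R)$, define:

- $Q^0_+(k)$, the sum over $j$ of the least energy of a function on the plane with jump $k_j$ across $\partial\Sigma_j$;
- $Q^0_-(k)$, the least energy of a function $v$ on the three sectors for which the traces $k_j+v|_{\partial\Sigma_j}$ agree on common rays;
- $(J_*k)_j=\frac12\sum_{l\ne j}k_l\circ\rho_{jl}$.

**Lemma 3.1 (Positivity at a triple junction).** *We have*
$$\operatorname{Re}\,(Q^0_+-Q^0_-)(k,J_*k)\ge\tfrac14Q^0_+(k).$$

*Proof.* By density we may assume that each $k_j$ is smooth in $x$.

*Step 1. Logarithmic energies.* Let $q_j$ be the derivative of $k_j$ along the positively oriented curve $\partial\Sigma_j$. It is a measure with bounded density, compact support and total mass zero. Put

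$$I(q,q')=-\frac1{2\pi}\iint\log|w-w'|\,dq(w)\,d\bar q'(w').$$

The piecewise gradients of the minimizers are divergence free in the plane. Up to sign, their curls are $q_j$ in the first problem and $\sum_jq_j$ in the second. Hence

$$Q^0_+(k)=\sum_jI(q_j,q_j),\qquad Q^0_-(k)=I\Big(\sum_jq_j,\sum_jq_j\Big).$$

Reflections reverse orientation. So the measures associated with $J_*k$ are $-\frac12\mathsf Mq$, where $(\mathsf Mq)_j=\sum_{l\ne j}q_l\circ\rho_{jl}$. Therefore

$$(Q^0_+-Q^0_-)(k,J_*k)=\frac12\sum_{j\ne l}I\big(q_j,(\mathsf Mq)_l\big). \tag{3.1}$$

*Step 2. Two positive kernels.* Regard $q$ as a vector of six densities on $(0,\infty)$, one for each sector and each of its two rays. Let $K_0$ and $K_1$ be the forms with kernels

$$-\frac1{2\pi}\log|r-r'|\qquad\text{and}\qquad-\frac1{2\pi}\log|r-e^{2\pi i/3}r'|,$$

summed over components. Put $w=re^{i\pi/3}$. The kernel of $K_0-K_1$ is then the Green function of the upper half-plane, so $K_0-K_1\ge0$. If a density $s$ has total mass zero, then

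$$K_1(s,s)=\frac1{4\pi}\int_{\mathbb R}\Big|\int_0^\infty e^{-|\xi|\operatorname{Im}w-i\xi\operatorname{Re}w}s(r)\,dr\Big|^2\frac{d\xi}{|\xi|}\ge0. \tag{3.2}$$

*Step 3. Algebra.* Let $\mathsf P$ exchange the two densities on the same ray, and let $\mathsf R$ exchange the two densities of the same sector. These involutions satisfy $(\mathsf{PR})^3=1$. They generate a group of order six, whose elements sum to the matrix $\mathsf Z$ with all entries $1$. We have $\mathsf M=\mathsf P+\mathsf{RPR}$, which is symmetric, and

$$\mathsf{MP}=1+\mathsf{PR},\qquad \mathsf M(1+\mathsf R)=\mathsf Z-1-\mathsf R,\qquad \mathsf{MZ}=2\mathsf Z .$$

Separating terms on the same ray from terms on different rays gives

$$\sum_{j\ne l}I(q_j,q'_l)=(K_0-K_1)(\mathsf Pq,q')+K_1\big((\mathsf Z-1-\mathsf R)q,q'\big).$$

With $q'=\mathsf Mq$ this becomes

$$(K_0-K_1)\big((1+\mathsf{PR})q,q\big)+K_1\big((\mathsf Z+1+\mathsf R)q,q\big). \tag{3.3}$$

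The matrix $1+\mathsf{PR}+\mathsf{RP}$ is three times an orthogonal projection. So the real part of the first term is at least $\frac12(K_0-K_1)(q,q)$.

Let $s_j$ be the sum of the two densities of $\Sigma_j$; it has mass zero. By (3.2),

$$K_1\big((1+\mathsf R)q,q\big)=\sum_jK_1(s_j,s_j)\ge0,\qquad K_1(\mathsf Zq,q)=K_1\Big(\sum_js_j,\sum_js_j\Big)\ge0 .$$

Finally, $Q^0_+(k)=(K_0-K_1)(q,q)+K_1((1+\mathsf R)q,q)$. Thus the real part of (3.3) is at least $\frac12Q_+^0(k)$, and (3.1) gives the claim. ∎

**Remark 3.2.** This is where (A1) is essential. For any number of edges, $\mathsf{MP}=1+(\mathsf{RP})^2$. With four edges, as in the square, this matrix is singular and the argument gives no coercivity.

### 3.2 A Gårding inequality

For each junction $v$, choose a smooth function $\chi_v$ of the distance to $v$ along $\Gamma$. It equals $1$ near $v$ and is supported in a small neighborhood of $v$. Choose these so that $\chi_0^2+\sum_v\chi_v^2=1$ for a smooth $\chi_0$. Let $J_v$ be the operator $J_*$ at $v$, and set

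$$J_0=\chi_0P\chi_0+\sum_v\chi_vJ_v\chi_v .$$

This operator is bounded on $H$. It fixes the constants and the function $g$ in (2.1). So it is bounded on $X$.

Call a sequence *null* if it is bounded in $X$ and its representatives tend to zero in $L^2_{\rm loc}$. By Rellich's theorem, this is equivalent to weak convergence to zero, for suitable representatives.

**Proposition 3.3 (Coercivity up to compact terms).** *There is $c>0$ such that, along every null sequence,*
$$\operatorname{Re}Q(k,J_0k)\ge c\|k\|^2+o(1).$$

*Proof.* We suppress the index of the sequence. By Rellich's theorem, $V_\pm(k)\to0$ in $L^2$ on bounded parts of the strips and of $W$. In $W$ we use here the condition on the trace.

*Step 1. Localization.* Let $\chi$ be $\chi_0$ or one of the $\chi_v$. Extend it to the plane, radially in the coordinate $w$ near each junction and near its mirror images, and as a constant elsewhere. For a second null sequence $\kappa$ we have $\chi V_\pm(\kappa)\in\mathcal A_\pm(\chi\kappa)$. By (2.3), both $Q_\pm(k,\chi\kappa)$ and $Q_\pm(\chi k,\kappa)$ equal

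$$\int\chi\,\nabla V_\pm(k)\cdot\nabla\overline{V_\pm(\kappa)}+o(1).$$

With $k^0=\chi_0k$ and $k^v=\chi_vk$, it follows that

$$Q(k,J_0k)=Q(k^0,Pk^0)+\sum_vQ(k^v,J_vk^v)+o(1), \tag{3.4}$$

$$Q_+(k)=Q_+(k^0)+\sum_vQ_+(k^v)+o(1). \tag{3.5}$$

*Step 2. The edges.* Split $k^0=k^{\rm ev}+k^{\rm od}$ into its even and odd parts under $P$. Then $k^{\rm od}\in H$ and $Q_-(k^{\rm ev})=0$. So

$$\operatorname{Re}Q(k^0,Pk^0)=Q_+(k^{\rm ev})+Q_-(k^{\rm od})-Q_+(k^{\rm od}).$$

Let $v=V_-(k^{\rm od})$, and let $P$ act on the strips through the variable $x$. The function $v^{\rm od}=\frac12(v-Pv)$ is defined off the vertical segments that end at junctions. Its energy is at most that of $v$, and its trace at $y=1$ is $-k^{\rm od}$. Multiply it by a cut-off $0\le\theta(x)\le1$ that vanishes near the junctions and equals $1$ on the support of $\chi_0$. The product is a competitor for $\Lambda(k^{\rm od})$. Hence

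$$\Lambda(k^{\rm od})\le Q_-(k^{\rm od})+o(1).$$

By Lemma 2.3, there is $U$ on $W$ with trace $k^{\rm od}$ and energy at most $C_1\Lambda(k^{\rm od})$. Let $v'$ be the minimizer for $\Lambda(-k^{\rm od})$. Then $((1-t)v',tU)\in\mathcal A_+(k^{\rm od})$. The choice $t=1/(1+C_1)$ gives

$$Q_+(k^{\rm od})\le\frac{C_1}{1+C_1}\Lambda(k^{\rm od}).$$

Together these estimates yield

$$\operatorname{Re}Q(k^0,Pk^0)\ge Q_+(k^{\rm ev})+c\Lambda(k^{\rm od})+o(1)\ge c'Q_+(k^0)+o(1).$$

*Step 3. The junctions.* For null sequences $\kappa$ supported near $v$, we claim that $Q_\pm(\kappa)=Q^0_\pm(\kappa)+o(1)$.

Take the minimizer of either the true problem or the model problem. Multiply it by a cut-off equal to $1$ on the support of $\kappa$, and transplant it with the coordinate $w$. This gives a competitor for the other problem. For $Q_+$ we do this at each of the three distinct points $\sigma_j(v)$. The energy increases by at most $o(1)$, because the minimizers tend to zero in $L^2_{\rm loc}$; in the model we normalize them to have mean zero on a disc. This proves the claim.

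By polarization and Lemma 3.1,

$$\operatorname{Re}Q(k^v,J_vk^v)\ge\tfrac14Q_+(k^v)+o(1).$$

*Step 4. Conclusion.* By (3.4) and (3.5), $\operatorname{Re}Q(k,J_0k)\ge cQ_+(k)+o(1)$. Write $V_+(k)=(v,U)$, so that $k=U|_{\partial W}-v(\cdot,1)$. Subtract a constant from $U$ on each component of $W$ and extend the result to the plane. Lemma 2.3 then shows that $k$ lies within distance $CQ_+(k)^{1/2}$ of a fixed finite-dimensional subspace of $X$. Since $k\rightharpoonup0$, we obtain $\|k\|^2\le CQ_+(k)+o(1)$. ∎

The operator $J_0$ destroys analyticity, so it does not preserve the range of $B$. We now repair this.

**Lemma 3.4 (An analytic test operator).** *There are bounded operators $J,\tilde J$ on $X$ such that $JB=B\tilde J$ and Proposition 3.3 holds with $J$ in place of $J_0$.*

*Proof.* If there is no junction, take $J=\tilde J=P$. Otherwise lift the circles $T_j$ to $\mathbb R$. Each line is divided into intervals $e$, each with an adjacent face $l(e)$. For a family $\psi=(\psi_e)$ compatible with the periods, set

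$$(J_\psi k)_j(x)=\sum_e\psi_e(x)\,k_{l(e)}(c_e-x).$$

Then $J_0=J_\varphi$, where $\varphi_e=\chi_0^2\mathbf 1_e+\frac12\sum_{v\in\partial e}\chi_v^2$. Here $\varphi_e'\in C_c^\infty$, and $\sum_e\varphi_e=1$ on each line. If the $\psi_e$ are Schwartz functions, (2.2) gives

$$\|J_\psi k\|_H\le C\max_e\sup_x\,(1+|x|)^2\big(|\psi_e|+|\psi_e'|\big)\,\|k\|, \tag{3.6}$$

where $e$ runs through one period.

Let $\phi_e$ be the convolution of $\varphi_e$ with a Gaussian of unit mass and small width, and let $J=J_\phi$. This operator fixes constants. By (3.6), $\|J-J_0\|$ is as small as we wish. So Proposition 3.3 holds for $J$, with a smaller $c$.

The Fourier transform of $\phi_e'$ has Gaussian decay. Hence $\cosh(D)\phi_e-\varphi_e$ and $\sinh(D)\phi_e$ are Schwartz functions. The addition formula for $\cosh$ gives

$$\phi_e\cdot Bb=B\big[(\cosh(D)\phi_e)\,b+(\sinh(D)\phi_e)\,\tanh(D)b\big].$$

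This holds first for Schwartz functions $b$, and then by continuity for tempered distributions. The map $b\mapsto b(c_e-\cdot)$ commutes with $B$ and anticommutes with $\tanh D$. Therefore $JB=B\tilde J$, where

$$\tilde J=J_{\cosh(D)\phi}-J_{\sinh(D)\phi}\tanh(D).$$

This operator fixes constants. It is bounded by (3.6) and the identity $\Lambda(\tanh(D)b)\le[b]^2$, which is an equality. ∎

### 3.3 The two-sided estimate

For $\beta\in X$ and a bounded antilinear functional $\ell$ on $X$, put

$$\|\beta\|_\eta^2=\|B\beta\|^2+\eta\|\beta\|^2,\qquad \|\ell\|_{\eta}^*=\sup_{\beta\ne0}\frac{|\ell(\beta)|}{\|\beta\|_\eta}.$$

**Proposition 3.5.** *There is $C_0$, depending only on $\Omega$, with the following property. For every $\ell$ and all $0<\eta\le\eta'\le1$, the solution of (2.4) satisfies*

$$\|b_\eta\|_\eta\le C_0\|\ell\|^*_\eta, \tag{3.7}$$

$$\|\ell\|_\eta^*\le C_0\big(\|\ell\|_{\eta'}^*+\sqrt{\eta'}\,\|b_\eta\|\big). \tag{3.8}$$

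*Proof.* *Step 1. An a priori estimate.* We claim that, for all $b\in X$ and $0<\eta\le1$,

$$\|Bb\|\le C\big(\|Q(Bb,B\,\cdot)\|_\eta^*+\sqrt\eta\,\|b\|\big). \tag{3.9}$$

If this fails, there are $b_n$ and $\eta_n$ such that $k_n=Bb_n$ has norm one while both terms on the right tend to zero. For fixed $\beta$ we then have $Q(k_n,B\beta)\to0$. The range of $B$ is dense, so every weak limit point $k$ satisfies $Q(k,\cdot)=0$. By Lemma 2.5, $k_n\rightharpoonup0$.

Now test with $\beta_n=\tilde Jb_n$. Since $B\beta_n=Jk_n$, the norms $\|\beta_n\|_{\eta_n}$ are bounded. Hence $Q(k_n,Jk_n)\to0$, which contradicts Lemma 3.4.

*Step 2. Application to the solution.* Write $b=b_\eta$. By (2.4), and by (3.9) with parameter $\eta'$,

$$\|Bb\|\le C\big(\|\ell\|^*_{\eta'}+\sqrt{\eta'}\,\|b\|\big). \tag{3.10}$$

The imaginary part of (2.4) with $\beta=b$ gives $\eta\|b\|^2\le\|\ell\|_\eta^*\|b\|_\eta$. Together with (3.10) for $\eta'=\eta$, this proves (3.7). Equation (2.4) also gives $\|\ell\|_\eta^*\le C\|b\|_\eta$. Together with (3.10), this proves (3.8). ∎

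## 4. Non-resonance results

**Lemma 4.1.** *Suppose that $\ell(\beta)=\ell_0(B\beta)$, where $\ell_0$ is bounded on $X$. Then $\|b_\eta\|_\eta\le C_0\|\ell_0\|$. As $\eta\to0$, we have $\eta\|b_\eta\|^2\to0$, and $Bb_\eta$ converges in $X$ to the solution $k_0$ of $Q(k_0,\cdot)=\ell_0$.*

*Proof.* The bound is (3.7). By (2.4) and density, any weak limit point $k_0$ of $Bb_\eta$ solves $Q(k_0,\cdot)=\ell_0$. This solution is unique by Lemma 2.5.

For any $b'\in X$, the difference $b_\eta-b'$ solves (2.4) with the functional $Q(k_0-Bb',B\,\cdot)-i\eta\langle b',\cdot\rangle$. By (3.7),

$$\|b_\eta-b'\|_\eta\le C\big(\|k_0-Bb'\|+\sqrt\eta\,\|b'\|\big).$$

Let $\eta\to0$, and then let $Bb'\to k_0$. ∎

**Theorem 4.2 (Source in $W$ $\Longrightarrow$ limiting absorption).** *Let $\Omega$ be admissible, and let $G\in L^2$ vanish outside $W$. Then*

$$\|\nabla u_\eta\|_{L^2(W)}^2+E_\eta\le C\|G\|_{L^2}^2\qquad\text{for }0<\eta\le1 .$$

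*As $\eta\to0$, we have $E_\eta\to0$ and $\nabla u_\eta\to\nabla u_0$ in $L^2(W)$, where $u_0$ solves the welded problem (2.6).*

*Proof.* By Lemma 2.4, $\ell=\ell_0\circ B$ with $\ell_0$ as in Lemma 2.5. In $W$ we have

$$u_\eta=V_+(Bb_\eta)+\frac{u_G}{1+i\eta}. \tag{4.1}$$

The claims follow from Lemma 4.1, Lemma 2.5 and (2.5). ∎

## 5. Resonance and cloaking results

In this section, cloaking is always as seen from $W$.

**Lemma 5.1 (A criterion for cloaking).** *Fix a source and a number $K>1$. Suppose that, along a sequence $\eta\to0$,*

$$\|\ell\|_\eta^*\to\infty,\qquad \|\ell\|^*_{K\eta}\le\frac{\|\ell\|_\eta^*}{2C_0}.$$

*Along this sequence, $E_\eta\asymp(\|\ell\|_\eta^*)^2$, $\|\nabla u_\eta\|_{L^2(W)}\le C\sqrt{E_\eta}$, and the source is cloaked.*

*Proof.* The upper bound for $E_\eta$ follows from (3.7) and (2.5). The lower bound follows from (3.8) with $\eta'=K\eta$.

By (3.7) again, $k_\eta=Bb_\eta/\sqrt{E_\eta}$ is bounded in $X$. For fixed $\beta$, equation (2.4) gives

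$$|Q(k_\eta,B\beta)|\le\frac{|\ell(\beta)|}{\sqrt{E_\eta}}+\sqrt{2\eta}\,\|\beta\|\to0 .$$

By density and Lemma 2.5, $k_\eta\rightharpoonup0$. The remaining claims follow from (4.1), which holds for every source. ∎

### 5.1 Dipoles

A *dipole* at $z$ with moment $p$ is the source given by $G_p=p\,\mathbf 1_{\Delta}/|\Delta|$, where $\Delta$ is a small fixed disc centered at $z$. The averaging makes the self-energy finite. By the mean value property, $\ell(\beta)=p\cdot\nabla\bar u_\beta(z)$. Theorem 4.2 applies when $z\in W$.

**Theorem 5.2 (Dipole in $\mathcal C$ $\Longrightarrow$ cloaking).** *Let $\Omega$ be admissible and let $z\in\mathcal C$. A dipole at $z$ with real unit moment $p$ is cloaked. As $\eta\to0$, uniformly in $p$,*

$$E_\eta\asymp\Theta_\eta:=\eta^{-\omega(z)}\log(1/\eta).$$

*Proof.* Let $z\in F_j^*$ have coordinates $(x_0,1-\omega)$, where $0<\omega<1$. Define $L$ by $e^{2L}=1/\eta$. We show that $(\|\ell\|_\eta^*)^2\asymp Le^{2\omega L}\asymp\Theta_\eta$.

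Put $\kappa=B\beta_j$. By Lemma 2.4 and the interior gradient estimate for $V_+$,

$$\overline{\ell(\beta)}=\int m(\xi)e^{i\xi x_0}\hat\kappa(\xi)\,d\xi+O(\|B\beta\|),\qquad m(\xi)=i\tilde p_1\xi\cosh\omega\xi-\tilde p_2\xi\sinh\omega\xi .$$

Here $\tilde p$ is a real vector whose length is positive and does not depend on the direction of $p$.

*Step 1. Upper bound.* We have

$$\int\xi\tanh\xi\,(1+\eta\cosh^2\xi)|\hat\kappa|^2d\xi=[B\beta_j]^2+\eta[\beta_j]^2\le C\|\beta\|_\eta^2 .$$

By the Cauchy–Schwarz inequality,

$$(\|\ell\|_\eta^*)^2\le C+C\int\frac{|\xi|e^{2\omega|\xi|}}{1+\eta e^{2|\xi|}}\,d\xi\le CLe^{2\omega L}.$$

*Step 2. Lower bound.* Let all components of $\beta$ other than $\beta_j$ vanish. Take $\hat\kappa$ supported in $[L,L+d]$, where $d=1$ on a line and $d=2\pi/\lambda_j$ on a circle. On this interval let $\hat\kappa$ have modulus one and the phase that makes the integrand positive. Then

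$$\|\beta\|_\eta^2\le CL,\qquad |\ell(\beta)|\ge cLe^{\omega L}-C\sqrt L .$$

This gives the lower bound for large $L$.

*Step 3. Conclusion.* The two bounds imply $\|\ell\|^*_{K\eta}\le CK^{-\omega/2}\|\ell\|_\eta^*$ for small $\eta$, with $C$ independent of $K$. For a large fixed $K$, Lemma 5.1 therefore applies along every sequence $\eta\to0$. ∎

Milton and Nicorovici [9] considered dipoles whose moment is induced by the local field. Let $u_\eta^p$ be the solution for the source $G_p$, now with $p\in\mathbb C^2$, and let $\mathcal N_p$ be the Newtonian potential of this source. Define the reaction field $R_\eta p$ as the gradient at $z$ of $u_\eta^p-\mathcal N_p/(1+i\eta)$.

Let $u_\eta^{\rm in}$ be generated by a source $G^{\rm in}$ in $W$. A dipole with polarizability $\gamma\in\mathbb R\setminus\{0\}$ acquires the moment $p_\eta$ that solves

$$p_\eta=\gamma\big(\nabla u_\eta^{\rm in}(z)+R_\eta p_\eta\big).$$

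**Corollary 5.3 (Polarizable dipoles are invisible).** *If $z\in\mathcal C$, then $p_\eta$ is uniquely determined for small $\eta$, and $\nabla u_\eta^{p_\eta}\to0$ in $L^2(W)$.*

*Proof.* The matrix $R_\eta$ is symmetric by reciprocity. For a real unit vector $p$, the energy identity gives $p\cdot(\operatorname{Im}R_\eta)p=-2E_\eta+O(\eta)$. By Theorem 5.2, $\operatorname{Im}R_\eta\le-c\,\Theta_\eta$. Hence $\gamma^{-1}-R_\eta$ has an inverse of norm at most $C/\Theta_\eta$.

Reciprocity and the cloaking statement of Theorem 5.2 give

$$p\cdot\nabla u_\eta^{\rm in}(z)=\int_WG^{\rm in}\cdot\nabla u_\eta^p=o(\Theta_\eta^{1/2}).$$

So $p_\eta=o(\Theta_\eta^{-1/2})$. By Lemma 5.1, $\|\nabla u_\eta^{p_\eta}\|_{L^2(W)}\le C|p_\eta|\Theta_\eta^{1/2}\to0$. ∎

### 5.2 General sources

**Theorem 5.4.** *Let $\Omega$ be admissible, and let $G$ have compact support outside $\overline\Omega$. Let $\mathcal N$ be the Newtonian potential of $f$.*

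1. *If $\mathcal N|_\Omega$ extends harmonically to a neighborhood of $\overline{\Omega\cup\mathcal C}$, then $E_\eta\to0$.*
2. *Suppose that, for some $j$, $\mathcal N|_\Omega$ does not extend harmonically across $L_j$ to $F_j^*$. Then there are $\delta>0$ and a sequence $\eta\to0$ along which $E_\eta\ge\eta^{-\delta}$ and the source is cloaked.*

*Proof.* *Point 1.* Cut off the extension to obtain $\tilde{\mathcal N}\in C_c^\infty$, with $\tilde{\mathcal N}=\mathcal N$ near $\overline\Omega$ and $\Delta\tilde{\mathcal N}$ supported in $W$. Since $u_\beta$ is harmonic outside $\overline\Omega$,

$$\ell(\beta)=\int\nabla\mathcal N\cdot\nabla\bar u_\beta=\int\nabla\tilde{\mathcal N}\cdot\nabla\bar u_\beta=-\int_W\Delta\tilde{\mathcal N}\;\overline{V_+(B\beta)}.$$

Lemma 4.1 and (2.5) apply.

*Point 2.* We first show that $\eta^\delta\|\ell\|_\eta^*$ is unbounded for some $\delta>0$. Suppose instead that it is bounded for every $\delta>0$.

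Let $\tau=\partial_yu_G(\cdot,0)$ on $F_j^*$. If $\beta\in H$ has only a $j$-th component, integration by parts gives $\ell(\beta)=\int\tau\bar\beta_j\,dx$. If moreover $\hat\beta_j$ is supported in $L\le|\xi|\le L+1$ and $\eta=e^{-2L}$, then $\|\beta\|_\eta^2\le C(1+L)e^{-2L}\|\beta_j\|_{L^2}^2$. Hence, for every $\delta>0$,

$$\|\hat\tau\|_{L^2(L\le|\xi|\le L+1)}\le C_\delta\,e^{-(1-3\delta)L}.$$

So $\Psi=D^{-1}\sinh(yD)\tau$ is harmonic for $|y|<1$. It has the same Cauchy data as $u_G$ at $y=0$, and therefore agrees with $u_G$ on the outer side of $L_j$ near $L_j$. The function $\mathcal N-u_G$ is harmonic outside $\overline\Omega$. Thus $\mathcal N-u_G+\Psi$ continues $\mathcal N|_\Omega$ to $F_j^*$, contrary to the hypothesis.

Now fix $\delta$ such that $\eta^\delta\|\ell\|_\eta^*$ is unbounded, and choose $K>1$ with $K^\delta\ge2C_0$. Put $\eta_n=K^{-n}$. Since $\|\ell\|_\eta^*$ is monotone in $\eta$, the numbers $\eta_n^\delta\|\ell\|^*_{\eta_n}$ are unbounded. At each index where they reach a new maximum,

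$$\|\ell\|^*_{K\eta_n}\le K^{-\delta}\|\ell\|_{\eta_n}^*,\qquad \|\ell\|^*_{\eta_n}\ge c\,\eta_n^{-\delta}.$$

Lemma 5.1 applies along these indices. ∎

## 6. Admissible configurations

### 6.1 Polygons without a core

For a convex polygon, $\sigma_j$ is a Euclidean reflection, and it maps $\Omega$ outside $\overline\Omega$. The spine is a tree, so no edge has the same face on both sides. Condition (A2) therefore says that the closed mirror faces meet only at corners of $\Omega$.

**Proposition 6.1 (Triangles).** *Every triangle is admissible. For an equilateral triangle, $\overline{\Omega\cup\mathcal C}$ is the regular hexagon that has the corners of $\Omega$ as alternate vertices.*

*Proof.* Glue three strips along a tree with one junction and three legs. The result is a disc with three marked boundary points, so it is conformally equivalent to $\Omega$. By symmetry, the legs are the images of three radii under the Riemann map that takes the cube roots of unity to the corners. In the equilateral case they are the segments from the center to the corners, which gives the hexagon.

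It remains to check (A2). Consider two sides $L_1\subset\{\arg z=0\}$ and $L_2\subset\{\arg z=\alpha\}$ that meet at $0$. Suppose $\sigma_1z=\sigma_2z'\ne0$, with $z\in\overline{F_1}$ and $z'\in\overline{F_2}$. Both arguments lie in $[0,\alpha]$, so

$$|z|=|z'|,\qquad \arg z-\arg z'=2\pi-2\alpha>0. \tag{6.1}$$

Let $\Phi$ map the upper half-plane onto $\Omega$, taking $0,\pm1$ to the corners, with $\Phi(0)=0$. The curve $s\mapsto\Phi(is)$ contains the leg at $0$ and separates $F_1$ from $F_2$. Let $\alpha_1,\alpha_2$ be the other two angles. By the Schwarz–Christoffel formula, the direction of the tangent is

$$\text{const}\pm\frac{\alpha_2-\alpha_1}{\pi}\arctan s .$$

It varies by less than $\pi/2$, so $|\Phi(is)|$ is strictly increasing.

Continue the curve beyond the opposite side along a ray from the origin. We obtain a graph $\arg z=\vartheta(|z|)$, with $\overline{F_1}$ on or below it and $\overline{F_2}$ on or above it. This contradicts (6.1). ∎

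For more sides we use a theorem of Fukaya and Oh [6, Theorem 14.1]; see also [16]. It states that gluing strips of equal width defines a homeomorphism from the space of planar metric trees with $N\ge3$ infinite legs onto the moduli space of discs with $N$ marked boundary points.

**Proposition 6.2 (Other polygons).** *Every convex polygon with all angles at most $2\pi/3$ satisfies (A2). Condition (A1) holds for an open dense set of convex $N$-gons. For $N=4$ it fails only when the conformal modulus is that of a square. In particular, every rectangle other than a square is admissible.*

*Proof.* Let $d_j$ be the signed distance to the line through $L_j$, positive outside $\Omega$, and let $n_j$ be the outer normal. The condition on the angles gives $n_j\cdot n_l\le\frac12$ for $l\ne j$. If $z\in\overline{F_j}$ is not a corner, then $d_l(z)<0$, and

$$d_l(\sigma_jz)=d_l(z)+2|d_j(z)|\,n_j\cdot n_l<|d_j(z)|=d_j(\sigma_jz).$$

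Apart from the corners, the closed mirror faces thus lie in the disjoint sets $\{d_j>d_l\text{ for all }l\ne j\}$. This proves (A2).

The Schwarz–Christoffel formula parametrizes convex $N$-gons, up to similarity, by their marked discs and their angles. Trivalent trees form an open dense set among all trees, which gives the second claim. For $N=4$ the only other tree is the star, whose disc has fourfold symmetry. ∎

### 6.2 Shells with several cores

**Proposition 6.3 (Circular cores).** *Let $\Omega$ be bounded by $N\ge2$ circles. Then (A2) holds if the spine is trivalent, no edge has the same face on both sides, and the center of the outer circle lies outside the closed outer face. Every connected trivalent planar graph without bridges, with arbitrary edge lengths, is the spine of an admissible domain bounded by circles.*

*Proof.* On the Riemann sphere, the inversions $\sigma_j$ map $\Omega$ injectively into the $N$ disjoint discs complementary to $\Omega$. The conditions on the edges make $\zeta_j^{-1}$ injective on the closed strip. The condition on the center keeps the closed mirror faces away from $\infty$. This gives (A2).

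Given a graph as in the statement, attach a cylinder of height $1$ along the boundary of each of its $N$ complementary regions. The result is a planar Riemann surface with $N$ nondegenerate boundary curves. By Koebe's theorem it is conformally equivalent to a domain bounded by circles. Apply a Möbius map that sends to $\infty$ a point of one complementary disc lying outside the closed mirror face. The image is admissible. ∎

Such graphs exist for every $N\ge3$. They have $3N-6$ edge lengths, which is the dimension of the space of shells with $N-1$ circular cores modulo Möbius maps. For $N=2$ the spine is a circle. In that case, provided the mirror face is bounded, Theorems 4.2 and 5.2 give the exact critical circle for the eccentric core considered in [8].
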